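\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\def\R{\mathbf R}\def\T{\mathbf T}\def\Z{\mathbf Z}\def\N{\mathbf N}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\cL{\mathcal L}\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cG{\mathcal G}
\def\cF{\mathcal F}\def\cZ{\mathcal Z}\def\cP{\mathcal P}
\def\eps{\varepsilon}\def\s{\sigma}\def\one{\mathbf 1}
\def\g{\mathsf g}\def\r{\mathsf r}\def\bq{\mathbf q}\def\bZ{\mathbf Z}
\def\Law{\operatorname{Law}}

\begin{document}

\title[Hard spheres: all times and polynomial collision rates]{The linear Boltzmann equation for all times, and Brownian motion at polynomial collision rates, from a deterministic system of hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

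\begin{abstract}
We study a tagged particle in a gas of $N$ hard spheres of diameter $\eps$ at equilibrium on the torus, in dimension $d\ge2$, with collision rate $\alpha=N\eps^{d-1}\le N^\theta$ for some $\theta=\theta(d)>0$. We prove that its distribution follows the linear Boltzmann equation uniformly for all times, with a polynomial rate, and that its rescaled trajectory converges to a Brownian motion when $\alpha\to\infty$. Earlier derivations were confined to $O(\log\log N)$ mean free times.

The main step shows that the deterministic trajectory is shadowed by a weakly noisy one, at an entropy cost which is a small fraction of $N$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{From hard spheres to diffusion}
A sphere moving in a dilute gas of identical spheres obeys Newton's laws, yet its trajectory is expected to be Brownian on large scales. Kinetic theory explains this in two steps. With $N$ spheres of diameter $\eps$ in a unit volume, each has about $\alpha=N\eps^{d-1}$ collisions per unit time. If successive collisions are uncorrelated, the velocity of a tagged sphere is a Markov jump process, described by the linear Boltzmann equation. After $\alpha^2$ collisions the sphere has travelled a macroscopic distance, and the central limit theorem applies.

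The second step is classical. The first has to be justified during $\alpha^2$ collisions, so its time of validity determines the densities which can be reached.

\subsection{The time of validity}
Lanford \cite{La} derived the Boltzmann equation for a fraction of the mean free time. For a tagged particle at equilibrium, any fixed number of mean free times was reached in \cite{vBLLS,LS}. Bodineau, Gallagher and Saint-Raymond \cite{BGSR} proved convergence in $L^\infty$ for $\alpha t\ll(\log\log N)^{1-1/A}$, with $A$ arbitrarily large, and deduced the Brownian limit for $\alpha$ growing more slowly than $\sqrt{\log\log N}$.

Later works improved the rate, or treated other regimes. Foug\`eres \cite{F1,F2} obtained the error $\exp(-c|\log\eps|^{1-a})$ for times up to $(\log|\log\eps|)^{3/4-a}$. Equilibrium fluctuations were studied in \cite{BGSS}. Deng, Hani and Ma \cite{DHM1,DHM2} derived the nonlinear equation on the lifespan of a regular solution, with a polynomial error in $L^1$; on the torus they require $\alpha t\ll(\log|\log\eps|)^{1/2}$. To our knowledge, no result for the interacting gas goes beyond $\log\log N$ mean free times.

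The number of particles which influence the tagged one grows exponentially in time, and expansions in collision histories lose a factor exponential in that number. Moreover the whole gas should be involved after $O(\log N)$ collisions, so even a perfect control of collision trees would stop there. In this paper collision histories are used only on short windows, and the windows are joined by an entropy estimate.

\section{Strategy and main results}

\subsection{Backgrounds without self-interaction}
Polynomial time scales are known when the background particles do not collide with each other: see Lutsko and T\'oth \cite{LT} for the random Lorentz gas, and Matthies and Syntaka \cite{MS} for the ideal Rayleigh gas. In these models the particles not yet met by the tagged one are essentially independent of its past. In an interacting gas this source of independence is lost.

\subsection{The interacting gas}
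Consider $N$ spheres of diameter $\eps$ in $\T^d=(\R/\Z)^d$, $d\ge2$, moving freely between elastic collisions. The flow is defined almost everywhere \cite{Al}. It preserves the Gibbs measure $M_{N,\beta}$, under which positions are uniform subject to exclusion, and velocities are independent with law $M_\beta(v)=(\beta/2\pi)^{d/2}e^{-\beta|v|^2/2}$. As in \cite{BGSR}, the initial density is
$$f_N^0=M_{N,\beta}\,\rho^0(x_1),$$
where $\rho^0$ is a continuous probability density, with modulus of continuity $\varpi$. We denote by $f_N^{(1)}(t,x,v)$ the density of particle 1 at time $t$, and by $Y(t)=\int_0^tv_1(s)\,ds\in\R^d$ its displacement. By translation invariance, $(v_1(0),Y)$ is independent of $x_1(0)$ and has the same law as under $M_{N,\beta}$.

The linear Boltzmann equation is
\begin{gather*}
\partial_t\varphi_\alpha+v\cdot\nabla_x\varphi_\alpha=-\alpha\cL\varphi_\alpha,\qquad\varphi_\alpha(0,x,v)=\rho^0(x),\\
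\cL\varphi(v)=\iint\big[\varphi(v)-\varphi\big(v+((v_*-v)\cdot\omega)\omega\big)\big]M_\beta(v_*)\big((v-v_*)\cdot\omega\big)_+\,dv_*\,d\omega .
\end{gather*}
Let $\bar v$ be the stationary jump process with generator $-\alpha\cL$, and $\bar Y(t)=\int_0^t\bar v(s)\,ds$.

\subsection{Main results}
There is $\theta>0$, depending only on $d$, for which the next three theorems hold. In the first two, $C$ depends only on $d$ and $\beta$, and $N$ is large.

\begin{Thm}\label{kin}
If $1\le\alpha\le N^\theta$, then
$$\sup_{t\ge0}\int_{\R^d}\sup_{x\in\T^d}\big|f_N^{(1)}(t,x,v)-M_\beta(v)\varphi_\alpha(t,x,v)\big|\,dv\le C\big(N^{-\theta}\|\rho^0\|_{L^\infty}+\varpi(N^{-\theta})\big).$$
\end{Thm}

There is no restriction on $t$. For a polynomial number of collisions, the entire trajectory is approximated, with an error much smaller than the mean free path $1/\alpha$.

\begin{Thm}\label{path}
If $1\le\alpha\le N^{1/(2d)}$, the gas and the process $\bar v$ can be coupled so that, with probability at least $1-CN^{-\theta}$,
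$$v_1(0)=\bar v(0)\qquad\text{and}\qquad\sup_{0\le\alpha t\le N^\theta}\alpha\,|Y(t)-\bar Y(t)|\le CN^{-\theta}.$$
\end{Thm}

\begin{Thm}\label{brown}
Let $N\to\infty$ and $\alpha\to\infty$ with $\alpha\le N^\theta$, and set $\kappa_\beta=d^{-1}\int v\cdot\cL^{-1}v\,M_\beta\,dv$. Then $\tau\mapsto x_1(\alpha\tau)$ converges in law to the Brownian motion with generator $\kappa_\beta\Delta$ and initial law $\rho^0$. Moreover $f_N^{(1)}(\alpha\tau)\to\rho(\tau)M_\beta$ in $L^1_v(L^\infty_x)$, locally uniformly in $\tau\ge0$, where $\partial_\tau\rho=\kappa_\beta\Delta\rho$ and $\rho(0)=\rho^0$.
\end{Thm}

\subsection{Scope of the results}
The time range in Theorem \ref{path} is optimal up to the value of $\theta$.

\begin{Prop}\label{sharp}
If $\alpha t/N\to\infty$, then $\sqrt{\alpha/t}\,|\bar Y(t)|$ is bounded in probability, whereas $\sqrt{\alpha/t}\,|Y(t)|$ tends to infinity in probability.
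\end{Prop}

Two limitations should be noted. First, \cite{BGSR} gives a bound in $L^\infty_{x,v}$, involving only $\|\rho^0\|_{L^\infty}$, on its shorter time range. Since $0\le f_N^{(1)}\le\|\rho^0\|_{L^\infty}M_\beta$, Theorem \ref{kin} gives convergence in $L^p$ for every finite $p$, but not in $L^\infty_v$. Second, our exponent $\theta$ is small. We do not prove the Brownian limit in the whole dilute range $N\eps^d\to0$, that is $\alpha\ll N^{1/d}$.

\subsection{Structure of the paper}
Section \ref{s3} introduces a noisy gas, in which velocities receive tiny random kicks. Section \ref{s4} shows that the deterministic gas is shadowed by a noisy trajectory whose law has density at most $e^{\delta N}$ with respect to the noisy gas, where $\delta$ is a negative power of $N$. Section \ref{s5} shows that, on a window of logarithmic length, such a change of law affects few particles. In Section \ref{s6} we prove that a single collision amplifies the noise enough to make the next flight Markovian, and deduce Theorem \ref{path}. Theorem \ref{kin} is proved in Section \ref{s7}, and Theorem \ref{brown} and Proposition \ref{sharp} in Section \ref{s8}. Estimates on a single time step are postponed to the appendix.

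Several ideas come from elsewhere. Shadowing of random perturbations is classical for hyperbolic systems \cite{Ki}, and the balance between Jacobians and entropy is that of Pesin's formula \cite{Pe}. We use the convexity of hard-ball dynamics as in \cite{SC,BFK}. Weak noise and relative entropy were combined in \cite{OVY}, where the noise is part of the model; here it is only a tool. Lemma \ref{spread} adapts the pruning of \cite{BGSR}, Lemma \ref{marton} is a variant of Marton's coupling \cite{Ma}, and Lemma \ref{poisson} follows the Palm method of \cite{BB}. Independence of two test trajectories in a common environment goes back to \cite{BBS}.

\section{The noisy dynamics}\label{s3}

\subsection{Scaling and parameters}
Assume $1\le\alpha\le N^{1/(2d)}$. By a change of time unit we take $\beta=1$ and write $M=M_1$. Until Section \ref{s8}, lengths and times are multiplied by $\alpha$. The torus becomes $\Lambda=(\R/\alpha\Z)^d$, the generator of $\bar v$ becomes $-\cL$, and the diameter becomes $\s=\alpha\eps$. Thus
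$$N\s^{d-1}=\alpha^d,\qquad N^{-1/(d-1)}\le\s\le N^{-1/(2d-2)} .$$
Let $q=\alpha^{-d}dx\,M(v)dv$. For $m\le N$, the Gibbs measure $G_m$ is $q^{\otimes m}$ conditioned on the absence of overlaps, an event of probability $\cZ_m$. Adding a particle of law $q$ creates an overlap with probability at most $C\s$. Hence $1-C\s\le\cZ_{m+1}/\cZ_m\le1$, and
\begin{equation}\label{gibbs}
G_m\le2^rG_{m-r}\otimes q^{\otimes r}\quad(r\le m),\qquad\cZ_N^{-1}\le e^{C\s N}.
\end{equation}
For a small $\vartheta>0$, and with the constant $\Gamma=\Gamma(d)$ of Lemma \ref{spread}, set
$$R=\log\frac1\s,\quad\eta=\s^{3/2},\quad h=\s^\vartheta,\quad n=\lceil h^{-5/4}\rceil,\quad T_0=nh,\quad L=\frac{\log(1/h)}{100\,\Gamma},\quad\delta=h^{1/5}.$$
Constants $C,c$ depend only on $d$, while $C_\vartheta$ may also depend on $\vartheta$. All statements hold for each $\vartheta\le\vartheta_0(d)$ and $N$ large. We choose $\vartheta_0$ so that each of the finitely many factors $h^{-C}$ below is less than $\s^{-1/100}$. A probability is \emph{negligible} if it is smaller than any power of $\s$. This is the case for a standard Gaussian vector of $\R^d$ to exceed $R$. Relative entropy is denoted by $H(\cdot|\cdot)$.

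\subsection{The limit process}
From the velocity $v$, the process $\bar v$ jumps by $\Delta=r\omega$ at rate
$$j_v(d\Delta)=(2\pi)^{-1/2}\,r\,e^{-(v\cdot\omega+r)^2/2}\,dr\,d\omega\qquad(r>0,\ |\omega|=1).$$
The total rate lies between $c$ and $C(1+|v|)$, and $\|j_v-j_{v'}\|\le CR|v-v'|$ in total variation if $|v|,|v'|\le4R$. Let $\Pi(t,v;\cdot)$ be the law of the time and value of the next jump, given $\bar v(t)=v$. For these velocities,
\begin{equation}\label{lip}
\|\Pi(t,v;\cdot)-\Pi(t',v';\cdot)\|\le CR\,(|t-t'|+|v-v'|).
\end{equation}

\begin{Lem}\label{decay}
For $\ell\in(2\pi/\alpha)\Z^d\setminus\{0\}$, the function $\phi(t,v)=\E[e^{i\ell\cdot\bar Y(t)}\,|\,\bar v(0)=v]$ satisfies $\|\phi(t)\|_{L^2(M)}\le Ce^{-ct/\alpha^2}$.
\end{Lem}
\begin{proof}
We use the hypocoercivity argument of \cite{DMS}. We have $\partial_t\phi=i\ell\cdot v\,\phi-\cL\phi$. Put $a=\int\phi M$ and $b=\int v\phi M$. The operator $\cL$ has a spectral gap on functions of mean zero \cite[Lemma 6.1]{BGSR}, so $\frac d{dt}\|\phi\|^2\le-c\|\phi-a\|^2$. Also $|b|\le C\|\phi-a\|$, $\dot a=i\ell\cdot b$ and $\dot b=i\ell a+O((1+|\ell|)\|\phi-a\|)$. Therefore
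$$\tfrac d{dt}\operatorname{Re}(\overline{i\ell a}\cdot b)\ge\tfrac12|\ell|^2|a|^2-C(1+|\ell|^2)\|\phi-a\|^2.$$
For a small constant $c_1$, the quantity $\|\phi\|^2-c_1(1+|\ell|^2)^{-1}\operatorname{Re}(\overline{i\ell a}\cdot b)$ is comparable to $\|\phi\|^2$ and decays at rate $c|\ell|^2/(1+|\ell|^2)\ge c/\alpha^2$.
\end{proof}

\subsection{The noisy gas}
Give each particle a list $\xi=(\xi_k)_{0\le k<n}$ of independent standard Gaussian vectors, whose law is denoted by $\g$. The \emph{noisy dynamics} is the hard-sphere flow, interrupted at each time $kh$ by a \emph{kick} on every particle:
$$(v,\xi_k)\longmapsto(\bar\eta v+\eta\xi_k,\ \bar\eta\xi_k-\eta v),\qquad\bar\eta=\sqrt{1-\eta^2}.$$
On extended states $(x,v,\xi)$ this dynamics is deterministic and invertible, and it preserves $G_m\otimes\g^{\otimes m}$. Put $\bq=q\otimes\g$. Let $\Q$ be the law of the stationary noisy trajectory of $N$ particles on $[0,T_0]$. The state $Z(kh)$ is always taken before the kick. The \emph{free path} of a particle is its motion under the kicks alone. If its speed and its noises are at most $CR$, its velocity varies by less than $h^{-C}\eta\le\s^{5/4}$ along this path.

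A particle \emph{enters} a Lipschitz path $\gamma$ at $(t,\omega,v)$ if at time $t$ it has position $\gamma(t)+\s\omega$ and velocity $v$, with $(v-\dot\gamma(t))\cdot\omega<0$. If its extended state has law $\bq$ at all times, the mean measure of its entrances is $N^{-1}\lambda_\gamma$, where
\begin{equation}\label{flux}
\lambda_\gamma=\big((v-\dot\gamma(t))\cdot\omega\big)_-M(v)\,dt\,d\omega\,dv .
\end{equation}
Conditioning on an entrance amounts to conditioning the stationary measure on the position and velocity of that particle at time $t$. This is the usual flux formula for a measure-preserving flow.

\begin{Lem}\label{pencil}
Let $y$ be a path in $\Lambda$ with speed at most $1/h$, and $0<r\le g\le1$. The set of $u$ with $|u|\le3R$ such that $\operatorname{dist}(su,y(s))\le r$ for some $s\in[g,2L]$ has Lebesgue measure at most $h^{-C}(r/g)^{d-1}$.
\end{Lem}
\begin{proof}
For such a $u$, the distance stays below $3r$ during a further time $rh$. At a given time $s$, this confines $u$ to $(CRL)^d$ balls of radius $3r/s$. So the measure is at most $(rh)^{-1}\int_g^\infty(CRL)^d(r/s)^d\,ds$.
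\end{proof}

\section{Shadowing of the deterministic dynamics}\label{s4}

\begin{Prop}\label{shadow}
There is a Markov kernel, commuting with relabelling of the particles, which associates a noisy trajectory $\tilde Z$ with each hard-sphere trajectory $Z$ on $[0,T_0]$, with the following properties when $Z(0)$ has law $G_N$.
\begin{itemize}
\item[(i)] The law of $\tilde Z$ is at most $e^{h^{1/4}N}\Q$.
\item[(ii)] For each particle, the moduli of the velocity changes due to kicks sum to at most $\s$.
\item[(iii)] With probability at least $1-h^{1/4}$, the initial velocities of $Z$ and $\tilde Z$ are equal, and $|\tilde x_i(t)-x_i(t)|\le\s$ for all $i$ and $t$.
\end{itemize}
\end{Prop}

\subsection{Consequences of convexity}
Let $(\delta X,\delta V)$ be a first-order variation of a hard-sphere trajectory. Between collisions, $\frac d{dt}\delta X=\delta V$ and $\delta V$ is constant. At a collision with normal $\omega$ and relative velocity $w$, differentiation of the collision law shows that $\delta X$ undergoes an orthogonal reflection and that $\delta X\cdot\delta V$ increases by $\s|w\cdot\omega||\delta\omega|^2$. Therefore
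\begin{equation}\label{jacobi}
t\mapsto|\delta X(t)|\ \text{ is convex},\qquad\big[\delta X\cdot\delta V\big]_{t_1}^{t_2}\ge\int_{t_1}^{t_2}|\delta V|^2\ge\frac{(|\delta X(t_2)|-|\delta X(t_1)|)^2}{t_2-t_1}.
\end{equation}

Lift a trajectory to $\R^{dN}$ so that its final positions lie in $[0,\alpha)^{dN}$. Its \emph{diagram} is, for each particle $i$, the ordered list of its collisions. Each is labelled by the partner $j$ and by the vector $p\in\alpha\Z^d$ such that $|x_i-x_j-p|=\s$.

\begin{Lem}\label{unique}
Two hard-sphere trajectories on $[0,t]$ with the same initial velocities, final positions and diagram coincide.
\end{Lem}
\begin{proof}
The diagram matches the free flights $e$ of the two trajectories. Denote their durations by $t_e,t_e'$ and their velocities by $v_e,v_e'$. Put $\mathcal A=\frac12\sum_et_e|v_e|^2+V(0)\cdot X(0)$, and define $\mathcal A'$ likewise. At a collision $a$ of the first trajectory, the two velocities jump by $\pm\lambda_a\omega_a$ with $\lambda_a>0$. Summation by parts and conservation of energy give
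\begin{align*}
\mathcal A'-\tfrac12\sum_et'_e|v'_e-v_e|^2&=\sum_et'_e\big(v_e\cdot v'_e-\tfrac12|v_e|^2\big)+V(0)\cdot X'(0)\\
&=V(t)\cdot X(t)-\tfrac t2|V(0)|^2-\s\sum_a\lambda_a\,\omega_a\cdot\omega'_a .
\end{align*}
With $\omega_a$ in place of $\omega'_a$, the last expression equals $\mathcal A$. Hence $\mathcal A'\ge\mathcal A+\frac12\sum t'_e|v'_e-v_e|^2$. Exchanging the two trajectories gives $v_e=v'_e$ for all $e$. The final states thus agree, and so do the trajectories.
\end{proof}

\subsection{Regular and singular clusters}
In a step $[kh,(k+1)h]$, link two particles if their distance is at some time at most $\s+\s^{5/4}$. The connected components are the \emph{clusters} of that step. A cluster is \emph{regular} if it is a single particle, or a pair having a \emph{regular collision}: one with normal relative speed at least $h$, at a time at least $h^2$ away from both ends of the step. Other clusters are \emph{singular}. The next lemma is proved in the appendix.

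\begin{Lem}\label{clusters}
{\rm(a)} Under $G_N$, a given particle belongs to a singular cluster in a given step with probability at most $h^{19/10}$.

{\rm(b)} There are $K,A_1$ depending on $d,\vartheta$, and an event $\cG_0$, invariant under relabelling and of probability at least $1-N^{-10}$, on which the following holds. All speeds at times $kh\le T_0$ are at most $R$, and all clusters have at most $K$ particles. Set $r=h^C$ for a regular cluster and $r=\s^{A_1}$ for a singular one. If $X,X'$ are within $r$, in each coordinate, of the positions of the cluster at the two ends of the step, there is a trajectory of the cluster alone from $X$ to $X'$ with the same collisions. Its initial and final velocities $V,V'$ are smooth in $(X,X')$, and with $J=|\det\partial V/\partial X'|$,
$$\|D(V,V')\|+\|D^2(V,V')\|+\|D\log J\|\le1/r .$$
\end{Lem}

Let $\cG\subset\cG_0$ be the event on which, in addition, at most $h^{1/3}N$ pairs (particle, step) belong to singular clusters. By (a) and Markov's inequality, $G_N(\cG)\ge1-h^{1/4}$.

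\subsection{Proof of Proposition \ref{shadow}}
\emph{Step 1. Moving the positions.} Fix a trajectory in $\cG_0$, and let $X_k=X(kh)$. Consider $u=(u_0,\dots,u_{n-1})\in\R^{dNn}$, and put $u_n=0$. Let $\mathcal B$ be the box in which the coordinates of $u_{k,i}$ are at most $\s^{A_1+3}$ in modulus if particle $i$ is in a singular cluster in a step adjacent to time $kh$, and at most $h^{-2}\eta$ otherwise.

For $u\in\mathcal B$, join $X_k+u_k$ to $X_{k+1}+u_{k+1}$ cluster by cluster, using Lemma \ref{clusters}. By the convexity in \eqref{jacobi}, applied along the segment from $0$ to $u$, no particle moves by more than $\s^{5/4}/3$ at any time. Distinct clusters therefore do not meet. We obtain a hard-sphere trajectory in each step, and the diagram is unchanged.

Let $V_k^\pm(u)$ be the velocities just after and just before time $kh$, with $V_0^-=V(0)$. Let $J_k(u)$ be the product of the $J$'s over the clusters of step $k$. Set
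$$F(u)=(V_k^+-V_k^-)_{0\le k<n},\qquad\cH=-DF(0).$$
Since $\delta V_0^-=0$ and $u_n=0$, \eqref{jacobi} gives
\begin{equation}\label{coer}
u\cdot\cH u=\sum_k\big(u_{k+1}\cdot\delta V^-_{k+1}-u_k\cdot\delta V_k^+\big)\ge\frac1h\sum_k(|u_{k+1}|-|u_k|)^2\ge\frac{|u|^2}{hn^2}.
\end{equation}
In particular $\|\cH^{-1}\|\le4h^{-3/2}$.

At fixed $V(0)$, regard $X_0,\dots,X_n$ as independent variables. The map $(X_0,F)\mapsto(X_0,\dots,X_n)$ is block triangular, with Jacobian $\prod J_k^{-1}$. The map $(X_0,\dots,X_n)\mapsto(F,X_n)$ has Jacobian $|\det\cH|$. By composition, the deterministic flow satisfies
\begin{equation}\label{det}
\cJ:=\Big|\det\frac{\partial X(T_0)}{\partial X(0)}\Big|=\frac{|\det\cH|}{\prod_kJ_k(0)}.
\end{equation}

\emph{Step 2. The kernel.} Let $g_\eta$ be the centred Gaussian density of covariance $\eta^2\mathrm{Id}$ on $\R^{dNn}$. On $\cG$, draw $u$ with density
$$\pi^{-1}|\det\cH|\,g_\eta(\cH u)\one_{\mathcal B}(u),$$
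where $\pi$ normalizes. Let $\tilde Z$ be the trajectory of Step 1, viewed as a noisy trajectory with noises $\xi_k=(V_k^+-\bar\eta V_k^-)/\eta$. Outside $\cG$, draw $\tilde Z$ from $\Q$ conditioned on (ii), an event of probability at least $1/2$. Property (iii) is clear.

\v Sid\'ak's inequality \cite{Si} states that a centred Gaussian vector lies in a symmetric box with probability at least the product of the probabilities for its coordinates. Here, before conditioning on $\mathcal B$, each coordinate has standard deviation at most $4h^{-3/2}\eta$. The wide constraints thus fail with negligible probability. There are at most $2dh^{1/3}N$ narrow ones, each holding with probability at least $c\s^{A_1+3}$. Hence
\begin{equation}\label{pi}
\pi\ge\exp(-C_\vartheta Rh^{1/3}N).
\end{equation}
Taylor's formula and Lemma \ref{clusters} give, for each coordinate,
\begin{equation}\label{taylor}
\cH u=O(h^{-C}\eta),\qquad V^+-\bar\eta V^-=-\cH u+O(h^{-C}\eta^2).
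\end{equation}
They also show that $\log J$ varies by $O(h^{-C}\eta)$ for each cluster. This proves (ii).

\emph{Step 3. The density.} In the local coordinates $(V_0^-,X_0,\dots,X_n)$, the density of $\Q$ at the trajectory $\tilde Z$ is
$$\cZ_N^{-1}\alpha^{-dN}M^{\otimes N}(V_0^-)\;g_\eta(V^+-\bar\eta V^-)\prod_kJ_k(u).$$
In the local coordinates $(V(0),X_n)$, the density of $G_N$ is $\cZ_N^{-1}\alpha^{-dN}M^{\otimes N}(V(0))/\cJ$. The map $(V(0),X_n,u)\mapsto(V(0),X_0+u_0,\dots,X_{n-1}+u_{n-1},X_n)$ has Jacobian one.

Moreover $(Z,u)\mapsto\tilde Z$ is injective on $\cG$. Indeed $\tilde Z$ has the same initial velocities, final positions and diagram as $Z$, so it determines $Z$ by Lemma \ref{unique}, and then $u$. By \eqref{det}, the part of the law of $\tilde Z$ coming from $\cG$ therefore has density
$$\frac1\pi\;\frac{g_\eta(\cH u)}{g_\eta(V^+-\bar\eta V^-)}\;\prod_k\frac{J_k(0)}{J_k(u)}$$
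with respect to $\Q$. By \eqref{pi} and \eqref{taylor} this is at most $\exp(C_\vartheta Rh^{1/3}N+Nnh^{-C}\eta)$. The remaining part has density at most 2, and (i) follows.\qed

\section{Control of the spreading of perturbations}\label{s5}

\subsection{Growth of the perturbed set}
Let $\bZ$ be a stationary noisy gas of $m\le N$ particles. Build a second gas $\bZ'$ at time 0 by removing the particles of a fixed set $I$ and adding finitely many new ones, whose extended states are functions of $\bZ_I(0)$. The removed and added particles are \emph{perturbed} from the start. Any other particle becomes perturbed at its first collision with a perturbed particle, in either gas. We call this event its \emph{arrival}. Until then it has the same trajectory in both gases.

The \emph{weight} of a particle is $w=1+|v|^2+|\xi|^2/n$, evaluated at its arrival, or at time 0 for removed and added particles. Let $W(t)$ be the total weight of the particles perturbed by time $t$. In each gas these particles exchange energy only among themselves, and $\eta n\le1$. By the triangle and Cauchy--Schwarz inequalities, the sum of their squared speeds is at most $2W(t)$.

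\begin{Lem}\label{spread}
There is $\Gamma=\Gamma(d)$ such that, for all $W_0\ge1$,
$$\P\big(\bZ'\text{ is well defined},\ W(0)\le W_0,\ W(t)>16W_0e^{\Gamma t}\text{ for some }t\big)\le e^{-W_0}.$$
The same holds from any starting time, and backwards in time.
\end{Lem}
\begin{proof}
\emph{Step 1. The law of the arrivals.} We claim that the joint law of $\bZ_I(0)$ and of the times and extended states of the first $r$ arrivals is bounded by
\begin{equation}\label{hist}
2^{|I|}\bq^{\otimes I}\prod_{j=1}^r\Big(2\sum_\gamma\lambda_\gamma(dt_j\,d\omega_j\,dv_j)\,\g(d\xi_j)\Big),\qquad t_1<\dots<t_r .
\end{equation}
Here $\gamma$ runs over the paths, in both gases, of the particles perturbed before $t_j$. These paths are determined by the preceding variables.

Fix a time $t$ and $r$ labels, and consider the event that these particles arrive in this order and are the only arrivals before $t$. Let $\mathbf y_j$ be the extended state at time 0 whose free path leads to the $j$th arrival. The state in $\bZ$ at time $t$ of the $|I|+r$ perturbed particles is obtained from $(\bZ_I(0),\mathbf y_1,\dots,\mathbf y_r)$ by free flights, kicks and transversal elastic collisions, contacts of a particle before its arrival being ignored. This correspondence has countably many branches, each preserving $\bq^{\otimes(|I|+r)}$. A branch is specified by the arrival times, and $t_j$ is a time at which the free path of $\mathbf y_j$ enters one of the paths $\gamma$.

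By stationarity and \eqref{gibbs}, the law of that state at time $t$ is at most $2^{|I|+r}\bq^{\otimes(|I|+r)}$. Bound the measure of the image by the sum over branches, and integrate $\mathbf y_r,\dots,\mathbf y_1$ in turn using \eqref{flux}. The factor $N^{-r}$ compensates for the choice of labels, and we obtain \eqref{hist} on this event. In particular simultaneous arrivals have probability zero. Finally take for $t$ the first point after $t_r$ of a grid, sum over the grid, and let its mesh go to zero. This proves the claim.

\emph{Step 2. The barrier.} Put $B(t)=16W_0e^{\Gamma t}$, and let $t_r$ be the first arrival at which $W>B$. Before that arrival, the number of paths $\gamma$ and the sum of their speeds are $O(B(t))$. So the $j$th factor of \eqref{hist}, multiplied by $e^{w_j/4}$ and integrated in $\omega_j,v_j,\xi_j$, is at most $C_0B(t_j)\,dt_j$, with $C_0=C_0(d)$. On the event considered,
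$$1\le e^{W_0/4}e^{-B(t_r)/4}\prod_je^{w_j/4},\qquad|I|\le W_0 .$$
Take $\Gamma=8C_0$ and sum over $r$. The probability is at most
$$e^{W_0}\int_0^\infty C_0B(t)\exp\Big(C_0\int_0^tB-\frac{B(t)}4\Big)dt\le e^{W_0}\int_0^\infty C_0B(t)e^{-B(t)/8}\,dt=e^{-W_0}.$$
The reversed dynamics has the same form, which gives the last assertion.
\end{proof}

We record the case $W_0=h^{-1/2}$, using $e^{\Gamma L}=h^{-1/100}$:
\begin{equation}\label{single}
\parbox{0.85\textwidth}{if one particle with speed and noises $O(R)$ is added, then outside a negligible event the perturbed particles follow, during a time $L$, at most $1/h$ paths, each of speed at most $1/h$.}
\end{equation}

\subsection{Changes of law with small entropy}
For a probability $\nu$ on a Polish space and $p\le1/4$, let $\nu_p$ be the law of a pair $(a,a')$, where $a$ has law $\nu$, and $a'$ equals $a$ with probability $1-p$ and is otherwise resampled from $\nu$.

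\begin{Lem}\label{marton}
Any two laws $\mu,\mu'$ on the $N$-fold product have a coupling $\pi$ with
$$H(\pi|\nu_p^{\otimes N})\le C\log(1/p)\big(pN+p^{-1}H(\mu|\nu^{\otimes N})+p^{-1}H(\mu'|\nu^{\otimes N})\big).$$
\end{Lem}
\begin{proof}
Couple the coordinates one after the other. By the chain rule it suffices to treat $N=1$. Let $f,f'$ be the densities and $E=\int f\log f+\int f'\log f'$. Put $m=\min(f,f')$, $a=f-m$, $a'=f'-m$ and $\tau=\int a$. The maximal coupling has density $m$ on the diagonal, plus the part $a\otimes a'/\tau$. Its entropy is at most
$$\int m\log m+\int a\log a+\int a'\log a'+2p+\tau\log\frac1{p\tau}.$$
Now $x\log x$ is superadditive, and $-\int m\log m\le\tau$ by Jensen's inequality. So the integrals sum to at most $E+\tau$. Also $\tau\log(1/\tau)\le\tau\log(1/p)+p$, and Pinsker's inequality gives $\tau\le\sqrt E\le p+E/p$.
\end{proof}

\begin{Prop}\label{transfer}
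Let $Z'$ be a random state of $N$ particles, measurable for a $\sigma$-field $\cF$, and let $\xi'$ be their noises during a time $L$. Assume
$$\Law(Z')\le e^{\delta N}G_N,\qquad\E\,H\big(\Law(\xi'|\cF)\,\big|\,\g^{\otimes N}\big)\le\delta N .$$
On a larger probability space there are $Z$ of law $G_N$, and $\xi$ of law $\g^{\otimes N}$ independent of $(\cF,Z)$, such that the expected number of particles whose trajectories on $[0,L]$ differ between $(Z,\xi)$ and $(Z',\xi')$ is at most $h^{1/30}N$.
\end{Prop}
\begin{proof}
Take $p=h^{1/10}$. By \eqref{gibbs}, $G_N$ and $\Law(Z')$ have entropy at most $2\delta N$ relative to $q^{\otimes N}$. Couple $Z$ to $Z'$ by Lemma \ref{marton}. Then, conditionally on $(\cF,Z)$, couple $\xi$ to $\xi'$ by the same lemma. By the chain rule and convexity, the joint law $\pi$ of the four variables has entropy at most $CpRN$ relative to $\pi_0=(q_p\otimes\g_p)^{\otimes N}$.

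Regard the particles whose state or noise is modified as removed and added. Let $W_0=h^{1/20}N$. Let $\mathcal E$ be the event that both gases are well defined, and that $W(0)>W_0$ or $W(L)>16W_0e^{\Gamma L}$.

Under $\pi_0$, particles are resampled independently with probability at most $2p$. Hence $\E e^{W(0)/8}\le e^{CpN}$. Moreover the restriction of $q^{\otimes N}$ to states without overlaps is at most $G_N$. Conditioning on the resampled coordinates and their new values, we may thus apply Lemma \ref{spread}. This gives $\pi_0(\mathcal E)\le e^{-cW_0}$, and the entropy inequality yields
$$\pi(\mathcal E)\le\frac{H(\pi|\pi_0)+\log2}{\log(1/\pi_0(\mathcal E))}\le CRh^{1/20}.$$
Outside $\mathcal E$, at most $16h^{1/25}N$ particles are perturbed.
\end{proof}

\section{Proof of the convergence of trajectories}\label{s6}

\subsection{Test paths}
Consider a stationary noisy gas of $m\in\{N-1,N-2\}$ particles, called the background. Let $\cP_\gamma$ be the point process of its entrances into a path $\gamma$, which has no effect on it.

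\begin{Lem}\label{poisson}
Let $\mu$ be a measure on triples $(u,\gamma_1,\gamma_2)$, under which $|u|\le3R$ and $u$ has density at most 1. Assume that the $\gamma_j$ are piecewise affine paths on a time interval of length at most $L$, and that on this interval
\begin{equation}\label{test}
|\dot\gamma_j-u|\le\s^{1/5},\qquad\operatorname{osc}\dot\gamma_j\le\s^{5/4},\qquad\s^{2/3}\le|\gamma_1-\gamma_2|\le\s^{1/5}.
\end{equation}
Then the total variation distance between $(\cP_{\gamma_1},\cP_{\gamma_2})$ and two independent Poisson processes of intensities $\lambda_{\gamma_1},\lambda_{\gamma_2}$ has $\mu$-integral at most $h^{-C}\s^{1/10}$. The same holds for a single path.
\end{Lem}
\begin{proof}
\emph{Step 1. Palm formula.} View the pair as one point process $\cP$, with mean measure $\lambda=\frac mN(\lambda_{\gamma_1}\oplus\lambda_{\gamma_2})$ of mass $O(RL)$. The factor $m/N$ changes the Poisson law by $O(RL\s)$. Let $0\le\Phi\le1$ be a functional, and let $U(t,\cP_0)$ be its expectation on the union of a configuration $\cP_0$ and a Poisson process of intensity $\lambda$ restricted to times after $t$. For a point $a$ at time $t_a$, put $f(a,\cP_0)=U(t_a,\cP_0\cup\{a\})-U(t_a,\cP_0)$. Differentiating $U(t,\cP_{\le t})$ gives
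$$\Phi(\cP)-\E\Phi(\mathrm{Poisson})=\sum_{a\in\cP}f(a,\cP_{<t_a})-\int f(a,\cP_{<t_a})\,\lambda(da).$$
So the distance is at most $2\int\lambda(da)\,\P(\cP^a_{<t_a}\ne\cP_{<t_a})$, for any coupling of $\cP$ with the process $\cP^a$ conditioned on an entrance at $a$.

Let $a=(t,\omega,v)$ be on $\gamma_j$, and take a stationary gas of $m-1$ particles at time $t$. Up to an error $C\s$, we obtain $\cP$ by adding a particle of law $\bq$, and $\cP^a$ by adding a particle at $(\gamma_j(t)+\s\omega,v)$. Run the dynamics backwards. In both cases the entrances before $t$ are those of the $m-1$ particles, unless a perturbed particle comes within $\s$ of $\gamma_1$ or $\gamma_2$. We may assume that the speed and noises of the added particle are at most $R$, and that \eqref{single} holds.

\emph{Step 2. The perturbation avoids the paths.} For the particle of law $\bq$, the perturbed paths have a translation-invariant law. They come within $\s$ of $\gamma_1$ or $\gamma_2$ with probability at most $h^{-C}\s^{d-1}$.

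For the other particle, translate so that $\gamma_j(t)=0$, and bound the flux factor in $\lambda$ by $CR$. The perturbed paths then no longer depend on $(u,\gamma_1,\gamma_2)$. Let $g=\s^{1/10}$. Both test paths are within $CL\s^{1/5}$ of the line $t'\mapsto-(t-t')u$. By Lemma \ref{pencil}, applied in the variable $u$, encounters before time $t-g$ contribute at most $h^{-C}\s^{1/10}$.

During $[t-g,t)$, the added particle has a collision with probability at most $CRg$, by \eqref{flux}. Otherwise it is the only perturbed particle, and it follows its free path. It then stays at distance more than $\s$ from $\gamma_j$, unless $|(v-\dot\gamma_j(t))\cdot\omega|\le2\s^{5/4}$. To reach the other path it needs a time at least $c\s^{2/3}/R$, and the line $t'\mapsto-(t-t')v$ must come within $3\s$ of that path. By Lemma \ref{pencil} in the variable $v$, this contributes at most $h^{-C}\s^{1/3}$.
\end{proof}

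If a particle following $\gamma$ collides at an entrance $(t,\omega,v)$, its velocity jumps by $((v-\dot\gamma(t))\cdot\omega)\omega$. The image of $\lambda_\gamma$ under this map is $dt\,j_{\dot\gamma(t)}(d\Delta)$.

Under $\Q$, particle 1 follows its free path until the first entrance of the gas formed by the others. Hence Lemma \ref{poisson} for one path shows that
\begin{equation}\label{first}
\parbox{0.85\textwidth}{under $\Q$, the joint law of $v_1(0)$ and of the time and jump of the first collision, if it occurs before $L$, is within $h$ in total variation of the same law for $\bar v$.}
\end{equation}

\subsection{The flight after a collision}
Let $s,\zeta\in h\N$ with $0<\zeta\le1$. Let $(\tau,\Delta)$ and $(\tau_+,\Delta_+)$ be the times and velocity jumps of the first two collisions of particle 1 after $s$. For Borel sets $A\subset\R^d$ and $B\subset[s+\zeta,s+L]\times\R^d$, put
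\begin{equation}\label{psi}
\psi=\one_{\{\tau<s+\zeta,\ \Delta\in A\}}\big(\one_B(\tau_+,\Delta_+)-\Pi(\tau,v_1(\tau+);B)\big).
\end{equation}
The next estimate is conditional on the exact state of the whole gas.

\begin{Prop}\label{flight}
Under $\Q$, we have $\E\big|\E[\psi\,|\,Z(s)]\big|\le h^{1/2}$.
\end{Prop}
\begin{proof}
Split according to the step containing $\tau$, and use the Markov property and stationarity. It suffices to prove the bound $Ch^{19/10}$ when $s=0$ and $\zeta=h$. Let $\psi_2$ be the part of $\psi$ in which the first partner is particle 2. By symmetry we must bound $N\E|\E[\psi_2|Z(0)]|$. By \eqref{gibbs}, up to a factor 4, we may integrate with particles 1 and 2 of law $\bq$, independent of the background formed by $3,\dots,N$.

\emph{Step 1. Reduction to a test path.} Let $\chi$ be the indicator of the following event: the pair $\{1,2\}$, evolving alone, has a regular collision in the first step with $\Delta\in A$, and its initial speeds and all its noises are at most $R$. By \eqref{flux}, $N\E\chi\le CRh$. Let $\gamma$ be the subsequent free path of particle 1 on $[h,L]$. Let $\Phi(\cP_\gamma)$ be the indicator that the time and jump of the first entrance lie in $B$. Put
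$$\psi^0=\chi\,\big(\Phi(\cP_\gamma)-p_\gamma\big),$$
where $p_\gamma$ is the mean of $\Phi$ for a Poisson process of intensity $\lambda_\gamma$. We claim that $N\E|\psi_2-\psi^0|\le Ch^{19/10}$.

If $\chi=0$ and $\psi_2\ne0$, then the cluster of particle 1 is singular or a negligible event occurs. Lemma \ref{clusters}(a) bounds the sum of these contributions over all partners.

If $\chi=1$, the background enters a path of the pair during $[0,h]$ with probability at most $CRh$. Suppose it does not, and consider the perturbation caused by adding particle 2 to the background at time $h$. It is determined by the background and by the extended state of particle 2 at time $h$. Given these, the state of particle 1 at time $h$ can be written
$$x_1=x_2-s'v_2+\s\omega+s'v_1,\qquad s'\in[h^2,h],$$
and its law is bounded by $CRN^{-1}ds'\,d\omega\,dv_1$ on $|v_1|\le3R$. The path $\gamma$ stays within $2\s$ of the line with velocity $v_1$ issued from $x_2-s'v_2$ at time $h-s'$. By \eqref{single} and Lemma \ref{pencil}, the perturbation comes within $\s$ of $\gamma$ on an event of probability at most $N^{-1}h^{-C}\s$.

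Outside these events, $(\tau_+,\Delta_+)$ is given by the first point of $\cP_\gamma$. Finally $|p_\gamma-\Pi(\tau,v_1(\tau+);B)|\le CRh$ by \eqref{lip} and the Lipschitz bound on $j_v$. The claim follows.

\emph{Step 2. Two copies of the noise.} Let $\nu$ be the restriction of $Nq^{\otimes2}$ to the states $(z_1,z_2)$ for which $\chi$ can be nonzero. Its mass is at most $CRh\le1$. Keep the background, including its noises, and use two independent copies $\xi,\xi'$ of the noises of the pair. Primes refer to the second copy. By Cauchy--Schwarz,
$$\big(N\E|\E[\psi^0|Z(0)]|\big)^2\le C\int\nu(dz_1dz_2)\,\E\big[\chi\chi'\,(\Phi(\cP_\gamma)-p_\gamma)(\Phi(\cP_{\gamma'})-p_{\gamma'})\big].$$
For independent Poisson processes the right-hand side would vanish. We apply Lemma \ref{poisson} to $\gamma,\gamma'$, with $u=v_1(h)$. On $\{\chi=1\}$ its density is at most $CRh\le1$. It remains to check \eqref{test} when $\chi=\chi'=1$, outside a set of measure $h^{-C}\s^{1/10}$. The square root of the resulting bound is then less than $h^2$.

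\emph{Step 3. Separation of the copies.} Let $y=x_1(0)-x_2(0)$, and let $w,w'$ be the relative velocities after the first kick. Then $|w-w'|\le4R\eta$ and
$$y+\tau w=\s\omega,\qquad\Delta=|w\cdot\omega|\,\omega,\qquad|w\cdot\omega|\ge h,\qquad\tau\in[h^2,h-h^2],$$
and similarly with primes. Hence $|\tau-\tau'|\le h^{-C}\s$, and for $t\in[h,L]$,
\begin{equation}\label{sep}
\gamma(t)-\gamma'(t)=(t-\tau)(\Delta-\Delta')+O(h^{-C}\s).
\end{equation}
With $e=w/|w|$ and $b=y-(y\cdot e)e$, we have $\s\omega=b-(\s^2-|b|^2)^{1/2}e$. Since $|e-e'|+|b-b'|\le h^{-C}\eta$, this gives $|\Delta-\Delta'|\le h^{-C}(\eta/\s)^{1/2}=h^{-C}\s^{1/4}$. All the upper bounds in \eqref{test} follow.

By \eqref{sep}, the lower bound holds if $|\Delta-\Delta'|\ge\s^{3/5}$. Otherwise $|\omega-\omega'|\le2\s^{3/5}/h$. Now $e$ is the direction of $\s\omega-y$, a vector of length at least $h^3$. So $|e-e'|\le h^{-C}\s^{8/5}$, and $w'$ is within $h^{-C}\s^{8/5}$ of the line $\R w$. Given $y$ and $\xi$, the vector $w'$ is Gaussian with covariance $2\s^3\mathrm{Id}$. This event therefore has probability at most $h^{-C}\s^{1/10}$.
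\end{proof}

\subsection{Iteration over the collisions}
Choose $\zeta\in h\N$ of order $h^\kappa$, where $\kappa=\kappa(d)>0$ is so small that $\zeta^{-2d-4}h^{1/30}\le1$ and that a flight of $\bar v$ exceeds $L/2$ with probability at most $\zeta$. Choose $T\in\zeta\N$ of order $\zeta^{-1/10}$.

\begin{Prop}\label{markov}
Consider a random noisy trajectory $\tilde Z$ on $[0,2T]$, with noises $\xi$, and complex random variables $S=(S_i)_{i\le N}$ of modulus at most 1. Assume that their joint law is invariant under relabelling, that Proposition \ref{shadow}(ii) holds, and that
$$\Law(\tilde Z)\le e^{\delta N}\Q,\qquad\E\,H\big(\Law(\xi\,|\,S,\tilde Z(0))\,\big|\,\g^{\otimes N}\big)\le\delta N .$$
Let $\tilde Y$ be the displacement of particle 1.

{\rm(a)} There is a coupling for which $\tilde v_1(0)=\bar v(0)$ and $\sup_{t\le T}|\tilde Y-\bar Y|\le\zeta^{1/2}$, with probability at least $1-C\zeta^{1/10}$.

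{\rm(b)} For $\ell$ as in Lemma \ref{decay}, $|\E[S_1e^{i\ell\cdot\tilde Y(T)}]|\le C(1+|\ell|)\zeta^{1/10}+Ce^{-cT/\alpha^2}$.
\end{Prop}
\begin{proof}
\emph{Step 1. Records.} Partition $\R_+\times\R^d$ into cells $[s,s+\zeta)\times A$, where $s\in\zeta\N$ and $A$ is a cube of side $\zeta$. Given a path with collision times $\tau_k$ and jumps $\Delta_k$, let $\r_0$ be its initial velocity, and $\r_k$ the cell of $(\tau_k,\Delta_k)$. Let $s_k$ be the left end of that cell, with $s_0=0$. Let $\hat v_k$ be the sum of $\r_0$ and the centres of the first $k$ cubes. Put $k_*=\zeta^{-1/5}$.

The cell $\r_k$ is \emph{allowed} if its time interval lies in $[s_{k-1}+\zeta,s_{k-1}+L]$, if $|\r_0|,|\hat v_k|\le R$, and if $k\le k_*$. The \emph{record} $(\r_0,\r_1,\dots)$ ends in failure at the first cell which is not allowed, and that cell is replaced by a single symbol $\dagger$. It ends in success at the first allowed cell with $s_k\ge T$.

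The record $\bar\r$ of $\bar v$ fails with probability at most $Ck_*R\zeta+CT/k_*\le C\zeta^{1/10}$. After the $k$th collision, the velocity of either process is within $Ck_*\zeta$ of $\hat v_k$. So if $\r=\bar\r$ is successful,
\begin{equation}\label{close}
\sup_{t\le T}|\tilde Y(t)-\bar Y(t)|\le Ck_*\zeta(T+R)\le\zeta^{1/2}.
\end{equation}

\emph{Step 2. One window.} Let $\cF_s$ be generated by $S$, $\tilde Z(0)$ and the noises used before $s$. By stationarity of $\Q$ and the chain rule, Proposition \ref{transfer} applies on $[s,s+L]$ with $\cF=\cF_s$, for each $s<T$ in $\zeta\N$. At $s=0$, together with \eqref{first} and symmetry, it shows that $(\r_0,\r_1)$ and $(\bar\r_0,\bar\r_1)$ are within $2h^{1/30}$ in total variation.

Next let $w_i$ be a fixed function, bounded by 1, of $S_i$ and of the path of particle $i$ before $s$. Let $\psi^{(i)}$ be \eqref{psi} for particle $i$. In the average $N^{-1}\sum_i\E[w_i\psi^{(i)}]$, replacing the trajectory after $s$ by the stationary one of Proposition \ref{transfer} costs at most $2h^{1/30}$. The noises of the latter are independent of $\cF_s$ and of its initial state, so Proposition \ref{flight} applies. By symmetry,
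\begin{equation}\label{mart}
|\E[w_1\psi]|\le3h^{1/30}.
\end{equation}

\emph{Step 3. All windows.} Let $\bar P_k$ be the conditional law of $\bar\r_{k+1}$ given $\bar\r_0,\dots,\bar\r_k$, for $k\ge1$. It is a mixture of the laws $\Pi(t,v;\cdot)$, with $t\in[s_k,s_k+\zeta)$ and $|v-\hat v_k|\le Ck_*\zeta$. By \eqref{lip}, when evaluated on the record $\r$, it is within $CRk_*\zeta$ of $\Pi(\tau_k,\tilde v_1(\tau_k+);\cdot)$ in total variation.

Compare the law of $(S_1,\r)$ with the law obtained by keeping $(S_1,\r_0,\r_1)$ and continuing with the kernels $\bar P_k$. Their distance is at most
$$\sum_{k\ge1}\E\sum_{B\text{ allowed}}\big|\P(\r_{k+1}=B\,|\,S_1,\r_0,\dots,\r_k)-\bar P_k(B)\big|,$$
where only records which have not ended contribute. Write each modulus as a product with its sign, and replace $\bar P_k$ by $\Pi(\tau_k,\tilde v_1(\tau_k+);\cdot)$, at a total cost $CRk_*^2\zeta$.

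Now sort the terms by $B$ and by the cell $\r_k=[s,s+\zeta)\times A$. As $\r_k$ is allowed, $\tau_k$ is the first collision after $s$. The index $k$ and the sign are then functions of $S_1$ and of the path before $s$. So each triple $(s,A,B)$ contributes one term of the form \eqref{mart}. There are at most $\zeta^{-2d-3}$ triples, and the distance is at most $CR\zeta^{3/5}$.

With Step 2, this shows that $\r$ and $\bar\r$ are within $C\zeta^{1/10}$ in total variation, and \eqref{close} gives (a). It also bounds the left-hand side of (b) by
$$\E\big|\E[e^{i\ell\cdot\bar Y(T)}\,|\,\bar\r_0,\bar\r_1]\big|+C(1+|\ell|)\zeta^{1/10}.$$
Since $(\bar\r_0,\bar\r_1)$ is determined by time $L\le T/2$, Lemma \ref{decay} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{path}]
Apply Proposition \ref{markov}(a), with $S=0$, to the trajectory given by Proposition \ref{shadow}. The entropy assumption follows from the bound on the density. By Proposition \ref{shadow}(iii), we obtain a coupling for which
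\begin{equation}\label{coupled}
\P\Big(v_1(0)\ne\bar v(0)\ \text{ or }\ \sup_{t\le T}|Y(t)-\bar Y(t)|>2\zeta^{1/2}\Big)\le C\zeta^{1/10}.
\end{equation}
Both $T$ and $1/\zeta$ are at least positive powers of $N$. Returning to the original units gives the theorem.
\end{proof}

\section{Proof of the estimate for all times}\label{s7}

It remains to exclude that the tagged particle recovers the memory of its initial state at some later time.

\begin{Prop}\label{late}
Assume $\alpha^2\le T^{1/2}$. For $t\ge2T_0$, $\ell\in(2\pi/\alpha)\Z^d\setminus\{0\}$ and measurable $\chi$ with $|\chi|\le1$,
$$\big|\E[\chi(v_1(0))e^{i\ell\cdot Y(t)}]\big|\le C(1+|\ell|)\zeta^{1/100}.$$
\end{Prop}

\subsection{Information carried from one block to the next}
Cut time into blocks $[jT_0,(j+1)T_0]$. Partition $\R^{dN}\times[0,\alpha)^{dN}$ into equal cubes of side about $\s^{A_2}$, where $A_2=A_2(d,\vartheta)$ is large. The \emph{type} $\Omega_j$ of the deterministic trajectory in block $j$ consists of its diagram, and of the cube containing its initial velocities and final positions in that block. Let $P_0$ be the law of $\Omega_0$. A type is \emph{good} if it is realized by a trajectory in $\cG_0$.

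\begin{Lem}\label{types}
Two trajectories of the same good type $\Omega$ are within $N^{-4}$ in position at all times, and in velocity at the times $kh$. Each of them satisfies $P_0(\Omega)\ge e^{-C_\vartheta NR^2}/\cJ$.
\end{Lem}
\begin{proof}
Start from a trajectory in $\cG_0$. In Step 1 of the proof of Proposition \ref{shadow}, let $V_0^-$ and $X_n$ vary as well. Deterministic trajectories are the zeros of $F$. On a ball whose radius is a power of $\s$, the first two derivatives of $F$ and the gradients of $\log J_k$ are bounded by a power of $1/\s$. So are $\|\cH^{-1}\|$ and the dimension.

For $A_2$ large, the implicit function theorem thus gives a zero of $F$ for each point of the cube, with the same diagram and as close to the original trajectory as required. By \eqref{det}, $\cJ$ varies by at most a factor 2 among these trajectories. By Lemma \ref{unique} there are no others of this type. Finally $P_0(\Omega)$ is the integral of $\cZ_N^{-1}\alpha^{-dN}M^{\otimes N}/\cJ$ over the cube, on which all speeds are at most $2R$.
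\end{proof}

\begin{Lem}\label{info}
Let $m=2N$ and $\mathbf\Omega=(\Omega_j)_{j<m}$. There is an event $\mathcal E$, depending only on $\mathbf\Omega$ and invariant under relabelling, of probability at least $1-N^{-8}$, on which all types are good, and such that
$$H\big(\Law(\mathbf\Omega\,|\,\mathcal E)\,\big|\,P_0^{\otimes m}\big)\le C_\vartheta mNR^2 .$$
\end{Lem}
\begin{proof}
Let $\cJ_j$ be the Jacobian \eqref{det} of block $j$, and $\cJ_{\rm tot}$ that of $[0,mT_0]$. We first show that $\cJ_{\rm tot}\ge\prod_j\cJ_j$.

Write the tangent map of a block as $\delta X'=\mathsf a\,\delta X+\mathsf b\,\delta V$. By \eqref{jacobi}, $\mathsf a$ is invertible. The variations with $\delta V(0)=0$ reach the block in the form $\delta V=\mathsf B\,\delta X$. The matrices $\mathsf B$ and $\mathsf a^{-1}\mathsf b$ are symmetric, because the flow is symplectic. They are nonnegative by \eqref{jacobi}, applied for the second one to variations with $\delta X'=0$. Hence $|\det(\mathsf a+\mathsf b\mathsf B)|\ge|\det\mathsf a|$, and the claim follows.

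Two trajectories with the same sequence of good types stay close. If they also have the same final positions, their diagrams on $[0,mT_0]$ therefore agree. By Lemma \ref{unique}, the map $Z(0)\mapsto(V(0),X(mT_0))$ is injective for each such sequence. Let $P$ be the law of $\mathbf\Omega$. A change of variables for each sequence gives
$$\E\big[\one_{\{\text{all types good}\}}\,P(\mathbf\Omega)\,\cJ_{\rm tot}\big]\le\cZ_N^{-1}\le e^{N/2}.$$
Outside probability $mN^{-10}+e^{-N/2}$, all types are thus good and $P(\mathbf\Omega)\le e^N/\prod\cJ_j$. By Lemma \ref{types}, this implies $P(\mathbf\Omega)\le e^{C_\vartheta mNR^2}\prod P_0(\Omega_j)$. Let $\mathcal E$ be the event that all types are good and that this last inequality holds.
\end{proof}

\subsection{Proof of Proposition \ref{late}}
\emph{Step 1. Times $2T_0\le t\le N$.} At a cost $C|\ell|h$, we may assume $t\in h\N$. Adding to all velocities a vector $w$ with $|w|\le N^{-3}$ changes $G_N$ by $O(N^{-2})$ in total variation, and $Y(t)$ by $wt$. Averaging over $w$, we may assume that $\chi$ has Lipschitz constant $CN^3$, at a cost $C(1+|\ell|)N^{-2}$.

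Condition on $\mathcal E$. For each $j$, independently given $\mathbf\Omega$, draw a new deterministic trajectory from $G_N$ conditioned on having type $\Omega_j$. Apply to it the kernel of Proposition \ref{shadow}, and call the result $\tilde Z_j$. Its law is at most $2e^{h^{1/4}N}\Q$. By Lemma \ref{types}, its positions are within $2\s$ of the original ones in block $j$, outside probability $2h^{1/4}$.

By Lemma \ref{info} and the chain rule, some $j\ge N$ satisfies $\E H(\Law(\Omega_j|\Omega_{<j})|P_0)\le C_\vartheta NR^2$. Entropy decreases under a Markov kernel, so Proposition \ref{shadow}(i) gives
$$\E\,H\big(\Law(\tilde Z_j\,|\,\Omega_{<j})\,\big|\,\Q\big)\le C_\vartheta NR^2 .$$
Cut the block into intervals of length $2T$, and use the chain rule again. On one of them, $[s_0,s_0+2T]$ in the time of the block, the noises have conditional entropy at most $C_\vartheta NR^2T/T_0\le\delta N$, given $\Omega_{<j}$ and the past of $\tilde Z_j$.

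Put $s=jT_0+s_0+T-t$, a point of $h\N$ in $[0,jT_0)$. Let $j'<j$ be the block containing $s$, and set
$$S_i=e^{i\ell\cdot\tilde x_i(s_0)}\;\E\big[\chi(v_i(s))e^{-i\ell\cdot x_i(s)}\,\big|\,\Omega_{j'}\big].$$
By Lemma \ref{types}, the conditional expectation is within $C(1+|\ell|)/N$ of its argument. Let $\tilde Y$ be the displacement of particle 1 in $\tilde Z_j$ from time $s_0$. Stationarity of the deterministic gas gives
$$\E[\chi(v_1(0))e^{i\ell\cdot Y(t)}]=\E[S_1e^{i\ell\cdot\tilde Y(T)}]+O\big((1+|\ell|)h^{1/4}\big).$$
Proposition \ref{markov}(b), applied on $[s_0,s_0+2T]$, gives the required bound.

\emph{Step 2. Times $t\ge N$.} For $s\in[0,T]$, replace each initial velocity $v_i$ by $v_1+(1+s/t)(v_i-v_1)$. This fixes $v_1(0)$, and turns $Y(t)$ into $Y(t+s)-sv_1(0)$. Since $s/t\le N^{-3/4}$, a Gaussian entropy computation and Pinsker's inequality show that $G_N$ changes by $O(N^{-1/4})$ in total variation. Average over $s$, then use stationarity and \eqref{coupled}:
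$$\big|\E[\chi(v_1(0))e^{i\ell\cdot Y(t)}]\big|\le C(1+|\ell|)\zeta^{1/10}+\frac1T\,\E\sup_{b\in\R}\Big|\int_0^Te^{i\ell\cdot\bar Y(s)-ibs}\,ds\Big| .$$
The square of the supremum is at most $2\int_0^T|I(a)|\,da$, where $I(a)=\int_0^{T-a}e^{i\ell\cdot(\bar Y(s+a)-\bar Y(s))}ds$. In $|I(a)|^2$, the integrand at $(s,s')$ ends with an increment of $\bar Y$ over a time $\min(a,|s-s'|)$. The Markov property and Lemma \ref{decay} give
$$\E|I(a)|^2\le C\big(T^2e^{-ca/\alpha^2}+T\alpha^2\big).$$
So the last term above is at most $C(\alpha^2/T)^{1/4}\le C\zeta^{1/80}$.\qed

\subsection{Proof of Theorem \ref{kin}}
Use \eqref{coupled} with $\vartheta=\vartheta_0$. Use Proposition \ref{late} with a second value of $\vartheta$, so small that its time $2T_0$ is below the time $T$ of the first. Together with Lemma \ref{decay}, they give $\theta_1=\theta_1(d)>0$ such that, for $\alpha\le N^{\theta_1}$, all $t\ge0$ and all $\ell\in(2\pi/\alpha)\Z^d$,
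\begin{equation}\label{modes}
\int M(v)\Big|\E[e^{i\ell\cdot Y(t)}|v_1(0)=v]-\E[e^{i\ell\cdot\bar Y(t)}|\bar v(0)=v]\Big|\,dv\le C(1+|\ell|)N^{-\theta_1}.
\end{equation}
In the original units, reversibility and translation invariance give
\begin{gather*}
f_N^{(1)}(t,x,v)=M_\beta(v)\,\E[\rho^0(x+Y(t))\,|\,v_1(0)=-v],\\
\varphi_\alpha(t,x,v)=\E[\rho^0(x+\bar Y(t))\,|\,\bar v(0)=-v].
\end{gather*}
By convolution with a Jackson kernel, $\rho^0$ is within $C\varpi(1/D)$ of a trigonometric polynomial of degree $D$, whose coefficients are bounded by $\|\rho^0\|_{L^\infty}$. By \eqref{modes}, the error in Theorem \ref{kin} is at most $C\varpi(1/D)+CD^{d+1}N^{-\theta_1}\|\rho^0\|_{L^\infty}$. Take $D=\lceil N^\theta\rceil$ with $\theta\le\theta_1/(d+2)$.\qed

\section{Proof of the diffusive limit}\label{s8}

We are back in the original units.

\begin{proof}[Proof of Theorem \ref{brown}]
Since $\cL$ is self-adjoint with a spectral gap, $\bar Y(\alpha\tau)$ converges in law to the Brownian motion with generator $\kappa_\beta\Delta$ \cite[Theorem 2.32]{KLO}. A bounded interval of $\tau$ corresponds to $\alpha t=O(\alpha^2)$. If $\alpha\le N^{\theta/3}$, Theorem \ref{path} therefore transfers this convergence to $Y(\alpha\tau)$, which is independent of $x_1(0)$.

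By \cite[Section 6.1]{BGSR}, $M_\beta(\varphi_\alpha(\alpha\tau)-\rho(\tau))\to0$ uniformly in $(x,v)$ and locally uniformly in $\tau$. Both $\varphi_\alpha$ and $\rho$ are bounded by $\|\rho^0\|_{L^\infty}$, so the convergence also holds in $L^1_v(L^\infty_x)$. Theorem \ref{kin} gives the second assertion. We finally replace $\theta$ by $\theta/3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
The spectral gap gives $\E|\bar Y(t)|^2\le Ct/\alpha$. Under $M_{N,\beta}$, the mean velocity $U=N^{-1}\sum v_i$ is Gaussian with covariance $(\beta N)^{-1}\mathrm{Id}$. It is independent of the positions and of the velocities $v_i-U$. By Galilean invariance, $Y(t)-tU$ is independent of $U$. Hence, for every $a>0$,
$$\P\big(|Y(t)|\le a\sqrt{t/\alpha}\big)\le C\big(a\sqrt{N/(\alpha t)}\big)^d\longrightarrow0 .\qedhere$$
\end{proof}

\appendix
\section{The dynamics during one step}

We prove Lemma \ref{clusters}, in the units of Section \ref{s3}. Outside a negligible event, all speeds at the times $kh$ are at most $R$, and we assume this.

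\subsection{Size of the clusters}
Call a set of particles \emph{connected} if, evolving alone during the step, it forms a single cluster. We claim that $m$ given particles, with speeds at most $R$, are connected with $q^{\otimes m}$-probability at most $C_m(Rh/N)^{m-1}$.

Consider the first time at which the links connect the set. Take a spanning tree on the components present just before that time, or on the single particles if that time is 0, and remove a leaf. This splits the set into two connected sets whose separate evolutions come within $2\s$ of each other. Given both sets up to a translation of the second, this has probability at most $C_m\alpha^{-d}\s^{d-1}Rh=C_mRh/N$. The claim follows by induction.

If a cluster has more than $K$ particles, stop at the first time when a component exceeds $K$, and merge the earlier components one by one. This produces a connected set whose size lies in $[K,2K]$. By \eqref{gibbs}, such a set exists in some step with probability at most $C_KnN(Rh)^{K-1}$. This is less than $N^{-11}$ for $K=K(d,\vartheta)$ large. Similarly, particle 1 lies in a cluster of size between 3 and $K$ with probability at most $C_K(Rh)^2$.

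A singular pair falls into one of four cases. We list them with the probability, given by \eqref{flux} and \eqref{gibbs}, that particle 1 is in such a pair.
\begin{itemize}
\item The particles are within $2\s$ at an end of the step: $C\s$.
\item The impact parameter lies in $[\s,\s+\s^{5/4}]$: $CRh\s^{1/4}$.
\item The collision is within $h^2$ of an end of the step: $CRh^2$.
\item The normal relative speed is below $h$: $Ch^2$.
\end{itemize}
This proves (a).

\subsection{Regular clusters}
A single particle, and the centre of mass of a pair, move linearly. For a pair, let $y,y'$ be the relative positions at the ends of the step. Put $a=|y-\s\omega|$, $b=|y'-\s\omega|$, $e=(y-\s\omega)/a$ and $e'=(y'-\s\omega)/b$. The reflection law reads
$$\omega=\frac{e+e'}{|e+e'|}.$$
For a regular collision, $a,b\ge h^3$ and $\cos\varphi:=e\cdot\omega\ge h/(2R)$. The right-hand side depends on $\omega$ only through $\s\omega$, so it is locally a contraction of ratio $h^{-C}\s$. The solution $\omega(y,y')$ is therefore smooth on a ball of radius $h^C$, with first and second derivatives bounded by $h^{-C}$. The same holds for the relative velocities $w=-(a+b)e/h$ and $w'=(a+b)e'/h$.

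Varying the modulus of $w$, then its direction in and across the plane of incidence, we get from the mirror equation
$$\Big|\det\frac{\partial y'}{\partial w}\Big|=\frac{h^d}{(a+b)^{d-1}}\Big(a+b+\frac{2ab}{\s\cos\varphi}\Big)\Big(a+b+\frac{2ab\cos\varphi}{\s}\Big)^{d-2}.$$
Each of the last factors, multiplied by $\s$, is at least $h^C$ and has gradient at most $h^{-C}$. Hence $\|D\log J\|\le h^{-C}$.

\subsection{Singular clusters}
A cluster of $m\le K$ particles has diameter $O(C_\vartheta Rh)$, so it lifts to $\R^d$. In the variables $z=(X/\s,hV/\s)$ it is a system of spheres of unit diameter, evolving for a unit time, and we may take $|z|\le\s^{-4}$.

Let $U_m$ be the open set of initial states whose evolution has only binary transversal collisions, at distinct times in $(0,1)$. The number of collisions of $m$ spheres in $\R^d$ is bounded by a function of $m$ \cite{BFK}. By the Tarski--Seidenberg theorem, $U_m$ and the time-one map $\Phi$ are therefore semialgebraic. The map $\Phi$ is analytic on $U_m$, and the sequence of collisions is locally constant. The boundary of $U_m$ has dimension less than $2dm$, so some nonzero polynomial $P_m$ vanishes on it.

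A continuous semialgebraic function on a closed semialgebraic set has polynomial growth \cite[Proposition 2.6.2]{BCR}. Applying this on $\{(z,y):z\in U_m,\ yP_m(z)=1\}$ gives an exponent $p$ such that
$$\|D\Phi(z)\|+\|D^2\Phi(z)\|\le C_m\big(1+|z|+|P_m(z)|^{-1}\big)^p\qquad(z\in U_m).$$
After a linear change of variables, $P_m$ is a multiple of a polynomial which is monic in one variable. So the set $\{|z|\le\s^{-4},\ |P_m(z)|\le\s^A\}$ has measure at most $C_m\s^{A/\deg P_m-8dm}$. Choose $A=A(d,\vartheta)$ large, and use \eqref{gibbs} and a union bound over steps, ordered sets of labels and lifts. Outside probability $N^{-11}$, every cluster, in every ordering, satisfies $z\in U_m$ and $|P_m(z)|\ge\s^A$. Together with the bounds on speeds and sizes, this defines $\cG_0$.

On $\cG_0$, a ball around $z$ whose radius is a fixed power of $\s$ lies in $U_m$, and on it the first two derivatives of $\Phi$ are bounded by a fixed power of $1/\s$. By the convexity in \eqref{jacobi}, a variation with $\delta X(0)=0$ satisfies $|\delta X(h)|\ge h|\delta V(0)|$. So $\partial X'/\partial V$ has an inverse of norm at most $1/h$. The inverse function theorem now gives (b) with $r=\s^{A_1}$, for $A_1=A_1(d,\vartheta)$ large.\qed

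\end{document}
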